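\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}

\title{On the Asymptotic Uniqueness of Empirical\\ Kantorovich Potentials in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Kantorovich potentials govern the fluctuations of the empirical optimal transport cost. In fixed dimension, the usual route to a Gaussian limit requires the population potentials to be unique and non-constant. We show that a different pair of functions takes over when the dimension $d$ may grow with the sample size $n$. Up to constants and an error $o(\sqrt d)$, \emph{all} dual solutions of the unregularized problem between two samples agree with the Schr\"odinger potentials of the entropic population plan that has mutual information $\log n$. We prove this for strongly log-concave and log-smooth measures under the quadratic cost, uniformly in $d$, and for vectors with arbitrary i.i.d.\ coordinates under bounded additive costs, once $d$ exceeds a suitable multiple of $\log n$. A central limit theorem for the transport cost in growing dimension follows. In high dimensions it holds under the null hypothesis, and it covers disconnected supports on which the population potentials are not unique.
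\end{abstract}

\section{Introduction}

Let $\mu$ and $\nu$ be probability measures on Polish spaces, and let $c\ge0$ be a continuous, $\mu\otimes\nu$-integrable cost. The optimal transport cost has a primal and a dual description,
\[
T_c(\mu,\nu)=\min_{\pi\in\mathcal C(\mu,\nu)}\pi c=\max_{f\oplus g\le c}\ \mu f+\nu g ,
\]
where $\mathcal C(\mu,\nu)$ is the set of couplings and juxtaposition means integration. The maximizing pairs are the \emph{Kantorovich potentials}, and we denote their set by $S_c(\mu,\nu)$. In statistics, $\mu$ and $\nu$ are replaced by the empirical measures $\mu_n$ and $\nu_n$ of independent samples $X_1,\dots,X_n\sim\mu$ and $Y_1,\dots,Y_n\sim\nu$. If the population potentials $(f,g)$ are unique up to constants, then under regularity conditions $T_c(\mu_n,\nu_n)$ fluctuates like $\mu_nf+\nu_ng$ (del Barrio and Loubes 2019). This is a main motivation for the uniqueness criteria of Staudt, Hundrieser and Munk (2025).

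This approach has three limitations. It gives a degenerate limit under the null hypothesis $\mu=\nu$. It breaks down when uniqueness fails. Above all, it keeps the dimension $d$ fixed, although empirical measures need $\log n\gg d$ to approach their populations, and data rarely meet this condition. We determine the empirical potentials when $d$ is allowed to grow, and find that the first two limitations disappear in high dimensions.

The answer involves entropic transport, even though the empirical problem is not regularized. Let $I(\pi)=\KL(\pi\,|\,\mu\otimes\nu)$ be the mutual information of a coupling. For $\beta>0$, the minimizer $\pi_\beta$ of $\beta\,\pi c+I(\pi)$ over $\mathcal C(\mu,\nu)$ has the form
\begin{equation}\label{eq:eot}
\mathrm d\pi_\beta=e^{\iota_\beta}\dd(\mu\otimes\nu),\qquad \iota_\beta=\beta\,(f_\beta\oplus g_\beta-c).
\end{equation}
The \emph{Schr\"odinger potentials} $f_\beta,g_\beta$ are always unique up to constants. We define $\beta_n$ by
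\begin{equation}\label{eq:temp}
I(\pi_{\beta_n})=\log n
\end{equation}
and write $\pi_n,f_n,g_n$ for the plan and the potentials at $\beta_n$. We consider two settings, in both of which \eqref{eq:temp} has exactly one solution (Lemma~\ref{lem:temp}).

\begin{itemize}
\item[(A)] \emph{Log-concave measures.} The cost is $c(x,y)=|x-y|^2/2$ on $\RR^d$, and $\mu,\nu$ have densities $e^{-V},e^{-W}$ with $V,W\in C^2$ and $\mathrm{Id}\preceq\nabla^2V,\nabla^2W\preceq\kappa\,\mathrm{Id}$. No relation between $n$ and $d$ is imposed.
\item[(B)] \emph{Product measures.} We have $\mu=(\mu^0)^{\otimes d}$, $\nu=(\nu^0)^{\otimes d}$ and $c(x,y)=\sum_{\ell\le d}c^0(x^\ell,y^\ell)$. Here $\mu^0,\nu^0$ are arbitrary, and $c^0\ge0$ is bounded, continuous, and not $\mu^0\otimes\nu^0$-almost surely of the form $u\oplus v$. We require $\log n\le Rd$ for some $R<\sup_\beta I(\pi^0_\beta)$, where the superscript $0$ refers to the problem with one coordinate.
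\end{itemize}

\begin{theorem}\label{thm:main}
Assume (A) or (B), and let $n\ge3$ and $\theta=1/144$. Then
\begin{align}
\E\sup_{(\hat f,\hat g)\in S_c(\mu_n,\nu_n)}\Big(\Var_{\mu_n}(\hat f-f_n)+\Var_{\nu_n}(\hat g-g_n)\Big)&\le \frac{C\,d}{(\log n)^{\theta}},\label{eq:main1}\\
n\,\Var\big(T_c(\mu_n,\nu_n)-\mu_nf_n-\nu_ng_n\big)&\le \frac{C\,d}{(\log n)^{\theta}}.\label{eq:main2}
\end{align}
The constant $C$ depends only on $\kappa$ in (A), and only on $\mu^0,\nu^0,c^0,R$ in (B).
\end{theorem}

The bounds should be compared with
\[
\sigma_n^2=\Var_\mu(f_n)+\Var_\nu(g_n),
\]
which is typically at least of order $d$. By \eqref{eq:main1}, the whole dual solution set then collapses onto one deterministic pair. By \eqref{eq:main2}, the transport cost is asymptotically normal with variance $\sigma_n^2/n$, and any dual solution estimates this variance (Corollary~\ref{cor:clt}). In setting (A), this holds for every sequence of dimensions if $T_c(\mu,\nu)/d$ stays away from zero. It holds for \emph{all} $\mu,\nu$ in (A), including $\mu=\nu$, if $\log n=O(d)$. In setting (B), it holds for high powers of the standard example of non-uniqueness, the uniform measure on $[0,1]\cup[2,3]$ (Example~\ref{ex:disc}).

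The difficulty lies in the precision. Random coding arguments suggest the calibration \eqref{eq:temp}, but they match costs only up to errors of order $\sqrt d$ or more, which is the size of the fluctuations we want to identify. We show that such rough information improves itself. If the minimizing points of a $c$-transform over the sample are roughly typical for $\pi_n$, then its difference from $f_n$ is superconcentrated. An exact identity for optimal matchings passes this from one $c$-transform to all dual solutions.

Section~\ref{sec:related} reviews the literature. Section~\ref{sec:schr} compares matched pairs with entropic plans. Section~\ref{sec:unique} reduces Theorem~\ref{thm:main} to the superconcentration estimate, and Section~\ref{sec:limit} derives limit laws. The estimate is proved in Section~\ref{sec:proofs}, and Appendix~\ref{app} collects the remaining arguments.

\paragraph{Notation.}
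We write $L=\log n$ and assume $n\ge3$, so that $L>1$. The constant $C$ may change between lines and has the dependence stated in Theorem~\ref{thm:main}. The symbols $\E$ and $\Var$ refer to all random variables involved, while $\Var_\mu$ is the variance of a possibly random function under $\mu$. We set $(f\oplus g)(x,y)=f(x)+g(y)$ and $t_+=\max(t,0)$. The inequalities of Efron--Stein, Hoeffding and McDiarmid are used as in Boucheron et al.\ (2013).

\section{Related work}\label{sec:related}

Dual uniqueness for finite problems with non-degenerate masses goes back to Klee and Witzgall (1968). Staudt et al.\ (2025) carried it over to disconnected supports. Ford (2026) proved uniqueness for rectifiably connected supports and bounded the diameter of the dual solution set for an empirical marginal. Gonz\'alez-Sanz, Mordant and Sheng (2026) showed that semi-discrete potentials approach the population potential at rate $n^{-2/d}$ for $d\ge5$, up to logarithms. These bounds concern fixed $d$, and their rates do not tend to zero when $\log n=O(d)$.

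Limit laws for the empirical cost of a fixed pair of measures are due to Sommerfeld and Munk (2018), del Barrio and Loubes (2019), del Barrio et al.\ (2024) and Hundrieser et al.\ (2024), among others. Under the null hypothesis, Feng and Mordant (2026) and Feng (2026) recently treated the uniform measure on a flat torus of fixed dimension. Mordant (2026) proved a central limit theorem for assignment with independent costs. In growing dimension, normal limits are known for kernel statistics (Gao and Shao 2023), which, unlike $T_c$, are explicit functions of the data. We know of no published counterpart of Theorem~\ref{thm:main}.

Several of our tools have clear predecessors. The linearization by the Efron--Stein inequality is that of del Barrio and Loubes (2019). Transport under a constraint on the mutual information describes, to first order, source coding with a prescribed output law (Saldi et al.\ 2015; see also Bai et al.\ 2023), and Lemma~\ref{lem:match} is a random coding argument of this type. The proof in setting (A) follows the principle of Chatterjee (2014) that chaos implies superconcentration, and it uses the Hessian bounds of Chewi and Pooladian (2023). The proof in setting (B) is guided by the low temperature phase of the random energy model (Derrida 1981). The tree in Lemma~\ref{lem:tree} is classical and is related to the nesting property of optimal assignments (Buck et al.\ 2002).

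\section{Schr\"odinger potentials}\label{sec:schr}

In both settings, $\pi_\beta$ is the unique coupling of the form \eqref{eq:eot}, and its potentials are integrable (see Nutz and Wiesel 2022). We choose versions for which
\[
\pi_x=e^{\iota(x,\cdot)}\nu\qquad\text{and}\qquad\pi^y=e^{\iota(\cdot,y)}\mu
\]
are probability measures for all $x,y$, and drop the index $\beta$ when it is fixed. Every coupling $P$ satisfies
\begin{equation}\label{eq:id}
P\iota_\beta=\beta(\mu f_\beta+\nu g_\beta-Pc),\qquad \KL(P\,|\,\pi_\beta)=I(P)-P\iota_\beta .
\end{equation}
In (B), $\pi_\beta=(\pi^0_\beta)^{\otimes d}$, and $\iota,f,g$ are sums over the coordinates. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:temp}
The map $\beta\mapsto I(\pi_\beta)$ is continuous, strictly increasing, and tends to $0$ as $\beta\to0$. In (A) it is unbounded. For $\beta<\beta'$ we have $\KL(\pi_{\beta'}|\pi_\beta)\le I(\pi_{\beta'})-I(\pi_\beta)$.
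\end{lemma}

\subsection{The deficit}

For $k\in\{n-1,n\}$, let $\sigma$ be an optimal matching of $X_1,\dots,X_k$ with $Y_1,\dots,Y_k$. To break ties, we attach independent uniform labels to the pairs $(i,j)$ and take the optimal matching with the least sum of labels.

\begin{definition}
The \emph{deficit} at $\beta$ is $\Delta_\beta=L-\beta\big(\mu f_\beta+\nu g_\beta-\E T_c(\mu_{n-1},\nu_{n-1})\big)$.
\end{definition}

Joint convexity of $T_c$ gives $\E T_c(\mu_n,\nu_n)\le\E T_c(\mu_{n-1},\nu_{n-1})$. By exchangeability, therefore,
\begin{equation}\label{eq:typical}
\E\,\iota_\beta(X_1,Y_{\sigma(1)})\ge L-\Delta_\beta\qquad\text{for } k\in\{n-1,n\}.
\end{equation}

\begin{lemma}\label{lem:match}
Let $I=I(\pi_\beta)$ and suppose that $K=L-I>0$. Assume $\|\iota-I\|_{L^2(\pi)}\le B_0$, and $\|\iota-I\|_{L^2(P)}\le B_1$ for all couplings $P\le n\,\mu\otimes\nu$. Then, with an absolute constant $C$,
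\[
\Delta_\beta\le K+C(1+B_0)(B_0+B_1)/K .
\]
\end{lemma}

\begin{proof}
Let $k=n-1$, $\varrho=e^\iota\ind\{\iota\le L-K/2\}$ and $w_{ij}=\varrho(X_i,Y_j)/k$ for $i,j\le k$. Given $X_i$, the row sum $r_i$ has mean at most $1$ and variance at most $(n/k)e^{-K/2}$. Hence $\E(r_i-1)_+\le2e^{-K/4}$, and the same holds for the column sums $r_j'$. The matrix $w'_{ij}=w_{ij}/\max(1,r_i,r'_j)$ is doubly substochastic, and
\[
\textstyle\sum_{i,j}(w_{ij}-w'_{ij})\le\sum_i(r_i-1)_++\sum_j(r'_j-1)_+ .
\]
Complete it to a doubly stochastic matrix $w''\ge w'$. Let $P$ be the mean of the random measure $k^{-1}\sum w''_{ij}\delta_{(X_i,Y_j)}$, and define $P'$ in the same way from $w'$. Then $P$ is a coupling with $P\le n\,\mu\otimes\nu$, and $P'$ lies below both $P$ and $\pi$. By Chebyshev's inequality, $P'$ has mass $1-\delta$ with
\[
\delta\le\pi(\iota>I+K/2)+4e^{-K/4}\le C(1+B_0)^2/K^2 .
\]
The Cauchy--Schwarz inequality gives
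\[
P\iota-I=(P-P')(\iota-I)-(\pi-P')(\iota-I)\ge-\sqrt\delta\,(B_0+B_1).
\]
Since $\E T_c(\mu_k,\nu_k)\le Pc$, we have $\Delta_\beta\le L-P\iota$, and the claim follows.
\end{proof}

\subsection{Change of measure}

A small deficit means that a selected sample point behaves like a draw from $\pi_X$, however it was selected. Two distinct selected points behave like independent draws.

\begin{lemma}\label{lem:change}
Let $U$ be a random element independent of $(Y_1,\dots,Y_n)$, and let $X,X'\sim\mu$ be functions of $U$. Let $J,J'\le n$ be arbitrary random indices such that $D=L-\iota(X,Y_J)$ and $D'=L-\iota(X',Y_{J'})$ have expectation at most $\Delta$. Then $\E D_+\le\Delta+1$, and
\begin{enumerate}
\item[1)] if $\int e^{h(U,y)}\dd\pi_X(y)\le1$, then $\E\,h(U,Y_J)_+\le\Delta+2$;
\item[2)] if $\iint e^{h(U,y,y')}\dd\pi_X(y)\dd\pi_{X'}(y')\le1$, then $\E\,\ind_{J\ne J'}h(U,Y_J,Y_{J'})_+\le2\Delta+3$.
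\end{enumerate}
\end{lemma}

\begin{proof}
In case 1, bounding the term with index $J$ by the sum over all indices gives
\[
\E e^{h(U,Y_J)-D}\le\frac1n\sum_j\E e^{h(U,Y_j)+\iota(X,Y_j)}\le1 .
\]
With $h=0$ this yields $\E D_+\le\E D+\E e^{-D}\le\Delta+1$. Assertion 1 now follows from $h_+\le e^{h-D}+D_+$. In case 2, summing over pairs $j\ne j'$ gives $\E\ind_{J\ne J'}e^{h-D-D'}\le1$, and we use $h_+\le e^{h-D-D'}+D_++D'_+$.
\end{proof}

\section{Uniqueness}\label{sec:unique}

Two uniform measures on $n$ points are degenerate in the sense of linear programming, so $S_c(\mu_n,\nu_n)$ generally contains many pairs even modulo constants. We control all of them through one function, which describes how the optimal cost depends on a single observation.

\begin{definition}
For $k\in\{n-1,n\}$ and $j\le k$, let $M_j$ be the least total cost of matching $X_2,\dots,X_k$ with the points $Y_1,\dots,Y_k$ other than $Y_j$. The \emph{cavity function} is
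\[
F_k(x)=\min_{j\le k}\ c(x,Y_j)+M_j .
\]
\end{definition}

The function $F_k$ is independent of $X_1$. It satisfies $F_k(X_1)=kT_c(\mu_k,\nu_k)$, and at $X_1$ the minimum is attained by $j=\sigma(1)$. The following estimate is proved in Section~\ref{sec:proofs}.

\begin{theorem}[Superconcentration]\label{thm:super}
Assume (A) or (B). For $k\in\{n-1,n\}$, the function $G=F_k-f_n-\mu(F_k-f_n)$ satisfies
\[
\E\,\mu(G^2)\le CdL^{-1/36}\qquad\text{and}\qquad\E\,\mu(G^6)\le Cd^3 .
\]
\end{theorem}

The second ingredient uses that uniform measures on $k+1$ and on $k$ points are \emph{non}-degenerate. Let $p_j$ be the conditional probability that $\sigma(1)=j$, given everything except $X_1$ and its labels.

\begin{lemma}\label{lem:tree}
We have $\E\sum_{j\le k}p_j^2=2/(k+1)$.
\end{lemma}

\begin{proof}
Add an independent point $X_0$ with its own labels, and let $\sigma_i$ be the optimal matching after $X_i$ is removed from $X_0,\dots,X_k$. These matchings are almost surely the unique optimizers once a sufficiently small multiple of the labels is added to the costs. As $\sigma_0(1)$ and $\sigma_1(0)$ are conditionally independent with law $(p_j)$, the expectation equals $\PP(\sigma_0(1)=\sigma_1(0))$.

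For the perturbed costs, take an extreme optimal plan between the uniform measures on the $k+1$ rows and the $k$ columns. Its support is a forest. Each component has equal row and column mass, so the forest is a spanning tree, with $2k$ edges. A column is heavier than a row and thus has degree at least two, hence exactly two. We may therefore regard the columns as the edges of a tree on $\{0,\dots,k\}$.

Fix $i$ and assign to every other row the first edge of its path to $i$. This matching uses only pairs that are tight for an optimal dual solution. It is thus optimal and equals $\sigma_i$. Consequently, $\sigma_i(i')=\sigma_{i'}(i)$ holds exactly when $i$ and $i'$ are neighbours in the tree. There are $k$ such pairs among $\binom{k+1}2$, and exchangeability concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both settings are symmetric in the two samples. The Efron--Stein inequality bounds the left side of \eqref{eq:main2} by $\E\Var_\mu(F_n-f_n)$ plus the analogous term for $g_n$. So \eqref{eq:main2} follows from Theorem~\ref{thm:super}.

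For \eqref{eq:main1} it suffices to treat $\hat g$. Let $M=nT_c(\mu_n,\nu_n)$, and let $M_{ij}$ be the least total cost after deleting $X_i$ and $Y_j$. For every optimal pair $(\hat f,\hat g)$, weak duality gives $M_{ij}\ge M-\hat f(X_i)-\hat g(Y_j)$, with equality for $j=\sigma(i)$. Setting $e_j=(\hat g-g_n)(Y_j)$ and $N_{ij}=M_{ij}+g_n(Y_j)$, we obtain $e_{\sigma(i)}-e_j\le N_{ij}-N_{i\sigma(i)}$. Therefore
\[
\Var_{\nu_n}(\hat g-g_n)=\frac1{n^2}\sum_{i,j}(e_{\sigma(i)}-e_j)_+^2\le\frac1{n^2}\sum_{i,j}(N_{ij}-N_{i\sigma(i)})^2 .
\]
The right side does not depend on $(\hat f,\hat g)$. Since the $N_{1j}$ do not involve $X_1$, its expectation is
\[
\E\,\frac1n\sum_{j,j'}p_{j'}(N_{1j}-N_{1j'})^2\le\Big(n\,\E\sum_jp_j^2\Big)^{1/2}\|Z\|_4^2\le\sqrt2\,\|Z\|_4^2,\qquad Z=N_{11}-N_{12},
\]
by the Cauchy--Schwarz inequality and Lemma~\ref{lem:tree}. Now $Z=G(Y_2)-G(Y_1)$, where $G$ is the function in Theorem~\ref{thm:super} for $k=n-1$ with the roles of the samples exchanged, built from $X_2,\dots,X_n$ and $Y_3,\dots,Y_n$. Hence $\|Z\|_4^4\le\|Z\|_2\|Z\|_6^3\le Cd^2L^{-1/72}$.
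\end{proof}

\section{Limit laws}\label{sec:limit}

Consider a sequence of problems with $n\to\infty$. The dimension and the measures may vary with $n$, while $\kappa$, respectively $\mu^0,\nu^0,c^0,R$, stay fixed. For any measurable choice of $(\hat f,\hat g)\in S_c(\mu_n,\nu_n)$, put $\hat\sigma_n^2=\Var_{\mu_n}(\hat f)+\Var_{\nu_n}(\hat g)$.

\begin{corollary}\label{cor:clt}
If $\sigma_n^2L^\theta/d\to\infty$, then $\hat\sigma_n/\sigma_n\to1$ in probability and
\[
\frac{\sqrt n}{\sigma_n}\big(T_c(\mu_n,\nu_n)-\E T_c(\mu_n,\nu_n)\big)\to\mathcal N(0,1)\quad\text{in distribution.}
\]
In (A), the condition holds if $\log n=O(d)$, and also if $\liminf T_c(\mu,\nu)/d>0$.
\end{corollary}

The last assertion rests on the following bounds, proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:var}
In (A), let $\bar x,\bar y$ be the means of $\mu,\nu$ and let $T=T_c(\mu,\nu)$. Then $\sigma_n^2$ is at least each of
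\[
\frac{d\,n^{-4/d}}{4\kappa^3},\qquad\frac{|\bar x-\bar y|^2}\kappa,\qquad\min\Big(\frac{T^2}{4\kappa d},\frac T\kappa\Big).
\]
The fourth central moments of $f_n$ and $g_n$ are at most $C(d+|\bar x-\bar y|^2)^2$.
\end{lemma}

\begin{proof}[Proof of Corollary~\ref{cor:clt}]
In (B), $f_n$ and $g_n$ are sums of $d$ independent terms whose oscillation is at most that of $c^0$. With Lemma~\ref{lem:var}, their fourth central moments are thus at most $C(d+\sigma_n^2)^2=o(n\sigma_n^4)$ in both settings. Lyapunov's theorem applies to $\mu_nf_n+\nu_ng_n$, and Chebyshev's inequality shows that $(\Var_{\mu_n}f_n+\Var_{\nu_n}g_n)/\sigma_n^2\to1$ in probability. The errors in Theorem~\ref{thm:main} are $o(\sigma_n^2)$.
\end{proof}

\begin{example}[Null hypothesis]
Let $\mu=\nu$ in (A) and $\log n=O(d)$. The population Kantorovich potentials are unique and constant. Nevertheless $\sigma_n^2$ is of order $d$ by Lemma~\ref{lem:var}. The empirical potentials therefore stay at distance of order $\sqrt d$ from the constants, and the transport cost has Gaussian fluctuations of order $\sqrt{d/n}$.
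\end{example}

\begin{example}[Disconnected support]\label{ex:disc}
Let $\mu^0=\nu^0$ be uniform on $[0,1]\cup[2,3]$ and $c^0(x,y)=(x-y)^2$. For every $d$, the population potentials are not unique (Staudt et al.\ 2025). As $\beta\to\infty$, the plan $\pi^0_\beta$ tends to the diagonal coupling. By lower semicontinuity $I(\pi^0_\beta)\to\infty$, so (B) holds whenever $\log n=O(d)$.

We claim that $\liminf\sigma_n^2/d>0$, so that Corollary~\ref{cor:clt} applies. Otherwise, along a subsequence, $\beta_n\to\beta\in[0,\infty)$, the centered potentials $g_n^0$ tend to $0$ boundedly in probability, and $\Var_{\mu^0}(f_n^0)\to0$. The identity $\nu^0e^{\iota^0(x,\cdot)}=1$ shows that $f^0_n(x)$ tends to $-\beta^{-1}\log\nu^0e^{-\beta c^0(x,\cdot)}$, or to $\nu^0c^0(x,\cdot)$ if $\beta=0$. This limit is analytic and unbounded on $\RR$, so it cannot be constant on $[0,1]$.
\end{example}

\begin{remark}[One sample]\label{rem:one}
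In (A) we also have $n\Var\big(T_c(\mu_n,\nu)-\mu_nf_n\big)\le CdL^{-1/4}$. The proof is in Appendix~\ref{app}.
\end{remark}

\paragraph{Scope.}
The limit law is centered at the expected cost, as in del Barrio and Loubes (2019), and not at $T_c(\mu,\nu)$. We make no claim for unequal sample sizes, and for $\mu=\nu$ in fixed dimension Theorem~\ref{thm:main} gives no non-degenerate limit. The exponents have not been optimized.

\section{Proofs of the main results}\label{sec:proofs}

It remains to prove Theorem~\ref{thm:super}. For setting (A), we recall some properties of a probability measure $\rho$ on $\RR^d$ that is $\alpha$-log-concave, meaning that its negative log-density has Hessian $\succeq\alpha\,\mathrm{Id}$ (see Bakry et al.\ 2014). It satisfies the Poincar\'e and logarithmic Sobolev inequalities
\[
\Var_\rho h\le\alpha^{-1}\rho|\nabla h|^2,\qquad\KL(\rho'|\rho)\le(2\alpha)^{-1}\rho'\big|\nabla\log\tfrac{\mathrm d\rho'}{\mathrm d\rho}\big|^2,
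\]
as well as $\|h-\rho h\|_p\le C_p\alpha^{-1/2}\|\nabla h\|_p$ for $p\ge2$. If $Z$ is a centered draw from $\rho$, then for $u\in\RR^d$ and $0\le t<\alpha$,
\begin{equation}\label{eq:subg}
\E e^{\langle u,Z\rangle}\le e^{|u|^2/2\alpha},\qquad\E e^{t|Z|^2/2}\le(1-t/\alpha)^{-d/2},
\end{equation}
and the means of $\rho$ and of any $\rho'$ satisfy
\begin{equation}\label{eq:T1}
|\mathrm{mean}(\rho')-\mathrm{mean}(\rho)|^2\le2\alpha^{-1}\KL(\rho'|\rho).
\end{equation}
For $\alpha=1$, the measure $\rho$ is a $1$-Lipschitz image of the standard Gaussian $\gamma$ (Caffarelli 2000).

\begin{proof}[Proof of Theorem~\ref{thm:super} in setting (A)]
Translating $\mu$ or $\nu$ changes $c$ only by additive terms, so we may assume that both are centered. For $\beta>0$, set
\[
\alpha=\max(1,\beta/\sqrt\kappa),\qquad s^2=\beta^2d/\alpha .
\]

\medskip\noindent\textbf{Step 1.} We first study the conditional laws. Write $\iota=\beta(\langle x,y\rangle-\varphi(x)-\psi(y))$, and let $b(x)$ be the mean of $\pi_x$. Differentiating $\nu e^{\iota(x,\cdot)}=1$ gives $\nabla\varphi=b$ and $\nabla^2\varphi=\beta\Cov(\pi_x)$, and likewise for $\psi$. We argue as in Chewi and Pooladian (2023). Let $\alpha_*\ge1$ be the infimum of the eigenvalues of $\nabla^2W+\beta\nabla^2\psi$. Each $\pi_x$ is $\alpha_*$-log-concave, so $\nabla^2V+\beta\nabla^2\varphi\preceq(\kappa+\beta^2/\alpha_*)\mathrm{Id}$. The Cram\'er--Rao inequality gives $\Cov(\pi^y)\succeq(\kappa+\beta^2/\alpha_*)^{-1}\mathrm{Id}$. Hence
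\[
\alpha_*\ge1+\beta^2/(\kappa+\beta^2/\alpha_*),\qquad\text{that is,}\qquad\kappa\alpha_*(\alpha_*-1)\ge\beta^2 .
\]
Thus all $\pi_x$, and by symmetry all $\pi^y$, are $\alpha$-log-concave. In particular, $\varphi$ and $\psi$ have bounded Hessians, which justifies the differentiation below.

Since $\nabla_y\iota=\beta(x-\mathrm{mean}(\pi^y))$, we have $\pi|\nabla_y\iota|^2\le s^2$. The logarithmic Sobolev inequality for $\nu$ gives $I(\pi)\le s^2/2$, and the Poincar\'e inequality for $\pi_x$ gives $\int\Var_{\pi_x}(\iota)\dd\mu\le s^2/\alpha$. The function $x\mapsto\pi_x\iota(x,\cdot)$ has gradient $\beta\Cov_{\pi_x}(\iota,y)$, whose squared norm is at most $\beta^2\alpha^{-1}\Var_{\pi_x}(\iota)$. Its variance under $\mu$ is therefore at most $\beta^2s^2/\alpha^2\le\kappa s^2$. In summary,
\begin{equation}\label{eq:info}
I(\pi)\le s^2/2,\qquad\Var_\pi(\iota)\le(1+\kappa)s^2 .
\end{equation}

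\medskip\noindent\textbf{Step 2.} We bound the deficit. By Lemma~\ref{lem:temp}, we can fix $\beta<\beta_n$ such that $I=I(\pi_\beta)$ satisfies $I+s^{3/2}=L$. Then $1<L\le Cs^2$ by \eqref{eq:info}.

Let $P\le n\,\mu\otimes\nu$ be a coupling. By \eqref{eq:subg}, $\int\exp(\langle x,y\rangle^2/4|x|^2)\dd\nu(y)\le\sqrt2$. Jensen's inequality for the conditional laws of $P$ thus gives $P\langle x,y\rangle^2\le CdL$. Fourth moments of the marginals give $P\langle x,y\rangle^2\le Cd^2$. By \eqref{eq:T1} and Jensen's inequality, $\Var_\mu\varphi\le\mu|b|^2\le\min(d,2L)$. The same bound holds for $\Var_\nu\psi$, and $|\pi\langle x,y\rangle|^2\le d\,\mu|b|^2$. Since
\[
\iota-I=\beta\big(\langle x,y\rangle-\pi\langle x,y\rangle-(\varphi-\mu\varphi)-(\psi-\nu\psi)\big),
\]
we conclude that $\|\iota-I\|_{L^2(P)}\le C\beta\sqrt{d\min(d,L)}\le Cs^2$. For the last inequality, note that $\beta\sqrt{dL}=s\sqrt L$ if $\alpha=1$, and that $\beta d\le s^2$ otherwise. Lemma~\ref{lem:match} with $K=s^{3/2}$ now yields, for $\Delta=\Delta_\beta$,
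\begin{equation}\label{eq:defA}
\Delta+1\le Cs^{3/2},\qquad s^{3/2}\le\kappa\alpha d\,s^{-1/2}\le C\alpha d\,L^{-1/4}.
\end{equation}

\medskip\noindent\textbf{Step 3.} We show that the gradients of $F_k-f_\beta$ decorrelate. For almost every $x$ the minimizer $J(x)$ in $F_k(x)$ is unique, and
\[
\nabla(F_k-f_\beta)(x)=b(x)-Y_{J(x)} .
\]
Write $\mu=\Theta_\#\gamma$ with $\Theta$ $1$-Lipschitz. Let $U=(\xi,\xi')$ be a pair of standard Gaussian vectors with cross-covariance $r\,\mathrm{Id}$, independent of the samples. Put $X=\Theta(\xi)$, $J=J(X)$ and $Z=Y_J-b(X)$, and define $X',J',Z'$ from $\xi'$. We use the Gaussian covariance identity $\Var_\gamma h=\int_0^1\E\langle\nabla h(\xi),\nabla h(\xi')\rangle\dd r$. The chain rule applies almost everywhere because $\mu$ has a density, so
\begin{equation}\label{eq:cov}
\E\Var_\mu(F_k-f_\beta)=\int_0^1\E\langle Z,AZ'\rangle\dd r,\qquad A=D\Theta(\xi)D\Theta(\xi')^\top .
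\end{equation}
The matrix $A$ is a function of $U$ with norm at most $1$. By \eqref{eq:typical}, Lemma~\ref{lem:change} applies to $J$ and $J'$.

First consider the event $J\ne J'$. For $0<t\le\alpha/2$, the two bounds in \eqref{eq:subg} show that $h=t\langle y-b(X),A(y'-b(X'))\rangle-dt^2/\alpha^2$ is admissible in part 2 of the lemma. With $t=\alpha L^{-1/8}/2$ and \eqref{eq:defA}, we get
\[
\E\ind_{J\ne J'}\langle Z,AZ'\rangle\le(2\Delta+3)/t+dt/\alpha^2\le CdL^{-1/8}.
\]
On the event $J=J'$, we use the symmetry of $U$ and part 1 with $h=\alpha|y-b(X)|^2/4-d/2$ to obtain
\[
\E\ind_{J=J'}\langle Z,AZ'\rangle\le\E\ind_{J=J'}|Z|^2\le4(\Delta+2)/\alpha+2d\,\PP(J=J').
\]
Given the samples, the set $Q_j=\{J\circ\Theta=j\}$ has Gaussian measure $p_j$. Hypercontractivity states that $\xi$ and $\xi'$ both lie in $Q_j$ with probability at most $p_j^{1+q}$, where $q=(1-r)/(1+r)$. Jensen's inequality and Lemma~\ref{lem:tree} give
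\[
\PP(J=J')\le\Big(\E\sum_jp_j^2\Big)^q\le(2/n)^{(1-r)/2},
\]
whose integral over $r$ is at most $C/L$. Thus \eqref{eq:cov} is at most $CdL^{-1/8}$.

\medskip\noindent\textbf{Step 4.} We return to $\beta_n$. Let $b_n(x)$ be the conditional mean under $\pi_n$. By the Poincar\'e inequality, \eqref{eq:T1}, Lemma~\ref{lem:temp} and \eqref{eq:defA},
\begin{equation}\label{eq:transfer}
\Var_\mu(f_n-f_\beta)\le\mu|b_n-b|^2\le2\alpha^{-1}\KL(\pi_n|\pi_\beta)\le2s^{3/2}/\alpha\le CdL^{-1/4}.
\end{equation}
This proves the first claim, even with exponent $1/8$. Finally, $\nabla G(X_1)=b_n(X_1)-Y_{\sigma(1)}$. Here $Y_{\sigma(1)}\sim\nu$, and $b_n(X_1)$ is a conditional mean of a vector with law $\nu$. Both have $L^6$ norm at most $C\sqrt d$, and the $L^6$ Poincar\'e inequality gives the second claim.
\end{proof}

In setting (B) there are no gradients, and changing one coordinate may already change the minimizer in $F_k$. We therefore pass through a smoothed version of the cavity function.

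\begin{proof}[Proof of Theorem~\ref{thm:super} in setting (B)]
Changing one coordinate changes $F_k-f_n$ by at most $C$. McDiarmid's inequality gives the bound on the sixth moment, and also the variance bound for $L\le16$. We may thus assume $L>16$.

\medskip\noindent\textbf{Step 1.} We bound the deficit. As $L\le Rd$, we have $\beta_n\le C$. For $\beta\le\beta_n$, the function $\iota^0(x,\cdot)$ has oscillation at most $C\beta$ and its exponential has mean one, so $|\iota^0|\le C\beta$. It follows that
\[
I(\pi^0_\beta)=\int\big(\iota^0e^{\iota^0}-e^{\iota^0}+1\big)\dd(\mu^0\otimes\nu^0)
\]
is comparable to the squared norm of $\iota^0$ in $L^2(\mu^0\otimes\nu^0)$. Since $c^0$ has positive distance from the closed subspace of functions $u\oplus v$,
\begin{equation}\label{eq:comp}
d\beta^2/C\le I(\pi_\beta)\le Cd\beta^2 .
\end{equation}
Choose $\beta$ with $I(\pi_\beta)=L-L^{3/4}\ge L/2$. Then $\beta_n\le C\beta$ and $\Var_\pi\iota\le CL$. Under $\mu\otimes\nu$, the mean $\bar\iota$ of $\iota$ satisfies $|\bar\iota|\le Cd\beta^2\le CL$, and Hoeffding's inequality shows that $\exp((\iota-\bar\iota)^2/CL)$ has mean at most $2$. By Jensen's inequality, $P(\iota-\bar\iota)^2\le CL^2$ whenever $P\le n\,\mu\otimes\nu$. Lemma~\ref{lem:match} gives $\Delta_\beta\le CL^{3/4}$. By \eqref{eq:id} we have $\pi_n\iota_\beta\le L$, and hence
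\[
\Delta_{\beta_n}=\beta_n\big(\E T_c(\mu_{n-1},\nu_{n-1})-\pi_nc\big)=\frac{\beta_n}\beta\big(\Delta_\beta+\pi_n\iota_\beta-L\big)\le CL^{3/4}.
\]
From now on $\beta=\beta_n$, so that $d\beta^2$ is comparable to $L$. We set $\eta=L^{-1/36}$ and $\lambda=1+\eta$, and note that $L^{3/4}=\eta^9L$.

\medskip\noindent\textbf{Step 2.} We construct the smoothed function. With $\iota_j=\iota(\cdot,Y_j)$ and suitable random numbers $v_j$,
\[
\Psi:=-\beta G=\max_{j\le k}(\iota_j-v_j).
\]
Our goal is to show $\E\Var_\mu\Psi\le C\eta L$. Define
\[
v'_j=\max(v_j,L-\eta^7L),\qquad\Psi'=\max_j(\iota_j-v_j'),\qquad\Phi=\frac1\lambda\log\sum_je^{\lambda(\iota_j-v'_j)} .
\]
Each of $\Psi,\Psi',\Phi$ changes by at most $C\beta$ with one coordinate. Their centered $L^4(\mu)$ norms are therefore at most $C\sqrt L$.

Evaluate these functions at $X=X_1$, and let $D=L-\iota_{\sigma(1)}(X)$. As $v_{\sigma(1)}=L-D-\Psi$, we have $0\le\Psi-\Psi'\le(D+\Psi-\eta^7L)_+$. Moreover $\E(D+\Psi)_+\le C\eta^9L$, by \eqref{eq:typical}, Lemma~\ref{lem:change} and $\mu\Psi=0$. Hence
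\begin{equation}\label{eq:trunc}
\PP(\Psi\ne\Psi')\le C\eta^2,\qquad\E\Psi'\ge-C\eta^7L .
\end{equation}
Let $\omega_j=e^{\lambda(\iota_j-v_j'-\Phi)}$ be the Gibbs weights at $X$, let $H=-\sum\omega_j\log\omega_j$, and put $\bar\Delta=L-\E\sum\omega_j\iota_j$. Jensen's inequality gives $\sum\omega_j\iota_j+H\le\log\sum e^{\iota_j}$, and the right side has mean at most $L$. So $\E H\le\bar\Delta$. On the other hand,
\[
\sum_j\omega_j\iota_j=\Phi+\sum_j\omega_jv_j'-H/\lambda\ge\Psi'+L-\eta^7L-H/\lambda .
\]
Taking expectations yields $\bar\Delta\le C\eta^7L+\bar\Delta/\lambda$, and thus $\bar\Delta\le C\eta^6L$.

\medskip\noindent\textbf{Step 3.} We compute the increments of $\Phi$. Let $X^{\ell,a}$ be $X$ with its $\ell$-th coordinate replaced by $a$. For a function $z$ of $(\ell,a)$, write $\Sigma(z)=\sum_\ell\int z(\ell,a)\dd\mu^0(a)$. Define the following functions of $(\ell,a)$:
\[
u=\iota^0(a,\cdot)-\iota^0(X^\ell,\cdot),\qquad m=\pi^0_{X^\ell}e^{\lambda u}=\pi_a^0e^{\eta u},\qquad z_j=\frac{e^{\lambda u(Y_j^\ell)}}m-1,\qquad\bar z=\sum_j\omega_jz_j .
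\]
Then $|z_j|\le C\beta$, $1/C\le1+z_j\le C$, and
\begin{equation}\label{eq:incr}
\Lambda:=\lambda\big(\Phi(X^{\ell,a})-\Phi(X)\big)=\log m+\log(1+\bar z).
\end{equation}
Since $u$ is a log-likelihood ratio with $|u|\le C\beta$, we have $\pi_a^0u=\KL(\pi^0_a|\pi^0_{X^\ell})\le C\beta^2$. The inequalities of Jensen and Hoeffding give $\eta\,\pi^0_au\le\log m\le C\eta\beta^2$. The $\mu^0$-average of $\pi^0_au$ equals $I(\pi^0)+\KL(\nu^0|\pi^0_{X^\ell})\ge L/d$. Therefore, for every value of $X$,
\begin{equation}\label{eq:drift}
\eta L\le\Sigma(\log m)\le C\eta L .
\end{equation}

If $Y_j$ and $Y_{j'}$ were independent draws from $\pi_X$, then $\Sigma(z_j)$ and $\Sigma(z_jz_{j'})$ would be sums of $d$ independent centered terms bounded by $C\beta$. Their logarithmic moment generating functions at $\pm t$ would be at most $Ct^2L$. We may thus apply Lemma~\ref{lem:change} with $X'=X$, with $J,J'$ drawn independently from $(\omega_j)$, and with $h=\pm t\Sigma(\cdot)-Ct^2L$. For $t=\eta^3$, the bound on $\bar\Delta$ gives
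\begin{equation}\label{eq:small}
\E|\Sigma(\bar z)|+\E\sum_{j\ne j'}\omega_j\omega_{j'}|\Sigma(z_jz_{j'})|\le C\eta^3L .
\end{equation}

\medskip\noindent\textbf{Step 4.} We show that $\Phi$ has small variance. For $a\sim\mu^0$ the pair $(X,X^{\ell,a})$ is exchangeable, so $\E\Sigma(\Lambda)=0$. Insert $\log(1+\bar z)\le\bar z-\bar z^2/C$ into \eqref{eq:incr}. Then \eqref{eq:drift} and \eqref{eq:small} give $\E\Sigma(\bar z^2)\le C\eta L$. Since $\Lambda^2\le C(\log m+\bar z^2)$, the Efron--Stein inequality yields
\begin{equation}\label{eq:flat}
\E\Var_\mu\Phi\le\E\Sigma(\Lambda^2)\le C\eta L .
\end{equation}

\medskip\noindent\textbf{Step 5.} We show that $\Phi$ is close to $\Psi$. The reason is that diffuse Gibbs weights would give $\Phi$ a positive drift, which exchangeability rules out. Let
\[
\chi=\min\big(1,(\eta^3(\Phi-\Psi')-1)_+\big).
\]
One coordinate changes $\chi$ by at most $C\eta^3\beta$. By exchangeability,
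\[
\E\,\chi(X)\Sigma(\Lambda)=\tfrac12\,\E\,\Sigma\big((\chi(X)-\chi(X^{\ell,a}))\Lambda\big)\le C\eta^3L .
\]
Where $\chi>0$, we have $\max_j\omega_j=e^{-\lambda(\Phi-\Psi')}\le e^{-1/\eta^3}\le\eta^3$, and so $\sum_j\omega_j^2\,\Sigma(z_j^2)\le C\eta^3L$. Now insert $\log(1+\bar z)\ge\bar z-C\bar z^2$ into \eqref{eq:incr}. With \eqref{eq:drift} and \eqref{eq:small}, we find
\[
\E\,\chi(X)\Sigma(\Lambda)\ge\eta L\,\E\chi(X)-C\eta^3L .
\]
Hence $\E\chi(X)\le C\eta^2$. Together with \eqref{eq:trunc}, this shows that $\Gamma=\Psi-\Phi$ satisfies $|\Gamma(X)|\le2\eta^{-3}$ outside an event of probability $C\eta^2$. For an independent copy $X'$ of $X$, the Cauchy--Schwarz inequality and the $L^4$ bound from Step~2 give
\[
\E\Var_\mu\Gamma=\tfrac12\E\big(\Gamma(X)-\Gamma(X')\big)^2\le8\eta^{-6}+C\eta L\le C\eta L .
\]
With \eqref{eq:flat} and \eqref{eq:comp}, we conclude that $\E\,\mu(G^2)=\beta^{-2}\,\E\Var_\mu\Psi\le C\eta d$.
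\end{proof}

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Bai, Y., X. Wu and A. \"Ozg\"ur (2023). Information constrained optimal transport: from Talagrand, to Marton, to Cover. \emph{IEEE Trans. Inf. Theory} 69. arXiv:2008.10249.

Bakry, D., I. Gentil and M. Ledoux (2014). \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer.

Boucheron, S., G. Lugosi and P. Massart (2013). \emph{Concentration Inequalities}. Oxford University Press.

Buck, M. W., C. S. Chan and D. P. Robbins (2002). On the expected value of the minimum assignment. \emph{Random Structures Algorithms} 21.

Caffarelli, L. A. (2000). Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214.

Chatterjee, S. (2014). \emph{Superconcentration and Related Topics}. Springer.

Chewi, S. and A.-A. Pooladian (2023). An entropic generalization of Caffarelli's contraction theorem via covariance inequalities. \emph{C. R. Math.} 361. arXiv:2203.04954.

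del Barrio, E., A. Gonz\'alez-Sanz and J.-M. Loubes (2024). Central limit theorems for general transportation costs. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60.

del Barrio, E. and J.-M. Loubes (2019). Central limit theorems for empirical transportation cost in general dimension. \emph{Ann. Probab.} 47.

Derrida, B. (1981). Random-energy model: an exactly solvable model of disordered systems. \emph{Phys. Rev. B} 24.

Feng, S. (2026). Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher. arXiv:2610.14304.

Feng, S. and G. Mordant (2026). Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597.

Ford, W. (2026). Quantitative uniqueness of Kantorovich potentials. arXiv:2603.29595.

Gao, H. and X. Shao (2023). Two sample testing in high dimension via maximum mean discrepancy. \emph{J. Mach. Learn. Res.} 24.

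Gonz\'alez-Sanz, A., G. Mordant and S. Sheng (2026). Empirical optimal transport potentials: fast rates and a functional central limit theorem. arXiv:2608.00649.

Hundrieser, S., M. Klatt, A. Munk and T. Staudt (2024). A unifying approach to distributional limits for empirical optimal transport. \emph{Bernoulli} 30.

Klee, V. and C. Witzgall (1968). Facets and vertices of transportation polytopes. \emph{Mathematics of the Decision Sciences} 1.

Mordant, G. (2026). A central limit theorem for the random assignment problem. arXiv:2608.05123.

Nutz, M. and J. Wiesel (2022). Entropic optimal transport: convergence of potentials. \emph{Probab. Theory Related Fields} 184.

Saldi, N., T. Linder and S. Y\"uksel (2015). Randomized quantization and source coding with constrained output distribution. \emph{IEEE Trans. Inf. Theory} 61. arXiv:1309.2915.

Sommerfeld, M. and A. Munk (2018). Inference for empirical Wasserstein distances on finite spaces. \emph{J. R. Stat. Soc. B} 80.

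Staudt, T., S. Hundrieser and A. Munk (2025). On the uniqueness of Kantorovich potentials. \emph{SIAM J. Math. Anal.} 57. arXiv:2201.08316.

}

\appendix
\section{Auxiliary results and omitted proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:temp}]
Let $\beta<\beta'$ and $\delta=\pi_\beta c-\pi_{\beta'}c$. Using each plan as a competitor for the other gives
\[
\beta\delta\le I(\pi_{\beta'})-I(\pi_\beta)\le\beta'\delta ,
\]
so $\delta\ge0$. By \eqref{eq:id}, $\KL(\pi_{\beta'}|\pi_\beta)=I(\pi_{\beta'})-I(\pi_\beta)-\beta\delta$. This proves the stated inequality. It also proves strict monotonicity, because $\pi_\beta\ne\pi_{\beta'}$ when $c$ is not of the form $u\oplus v$.

Comparison with $\mu\otimes\nu$ gives $\beta\,\pi_\beta c+I(\pi_\beta)\le\beta(\mu\otimes\nu)c$. Hence $I(\pi_\beta)\to0$ as $\beta\to0$, and $\KL(\pi_{\beta'}|\pi_\beta)\le(\beta'-\beta)(\mu\otimes\nu)c$. By Pinsker's inequality, $\pi_\beta$ is continuous in total variation. As $c$ is uniformly integrable over $\mathcal C(\mu,\nu)$, the cost $\pi_\beta c$ is continuous, and so is $I(\pi_\beta)$ by the first display.

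In (A), Step~1 of Section~\ref{sec:proofs}, which does not use this lemma, gives $\Cov(\pi_x)\preceq\alpha^{-1}\mathrm{Id}$. Writing $\mathsf h$ for differential entropy, we get $I(\pi_\beta)\ge\mathsf h(\nu)-\frac d2\log(2\pi e/\alpha)\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:var}]
Let $(X,Y)\sim\pi_n$, $w=\bar x-\bar y$ and $\tau=\E|X-Y-w|^2$. Since $\nabla f_n(X)=\E[X-Y\,|\,X]$, and similarly for $g_n$, the $L^4$ Poincar\'e inequality gives the moment bound.

Let $\zeta(x)=\langle x-\bar x,\nabla V(x)\rangle-d$. Integration by parts shows $\mu(h\zeta)=\mu\langle x-\bar x,\nabla h\rangle$. In particular $\mu\zeta=0$ and $\mu\zeta^2\le(1+\kappa)d$. Taking $h=f_n$ gives
\[
\E\langle X-\bar x,X-Y\rangle\le(2\kappa d\Var_\mu f_n)^{1/2}.
\]
Adding the analogous bound for $g_n$ yields $\sigma_n^2\ge\tau^2/(4\kappa d)$. Similarly, $w=\mu(f_n\nabla V)$ and $\mu\langle w,\nabla V\rangle^2\le\kappa|w|^2$ imply $\sigma_n^2\ge|w|^2/\kappa$. As $\tau+|w|^2=2\pi_nc\ge2T$, the third bound follows.

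Finally, Stam's inequality and $\mu|\nabla V|^2\le\kappa d$ give $\mathsf h(X)\ge\frac d2\log(2\pi e/\kappa)$. Gaussians maximize entropy for a given variance, so $\mathsf h(X|Y)\le\mathsf h(X-Y)\le\frac d2\log(2\pi e\tau/d)$. Since $L=\mathsf h(X)-\mathsf h(X|Y)$, we obtain $\tau\ge d\,n^{-2/d}/\kappa$, which gives the first bound.
\end{proof}

\begin{proof}[Proof of Remark~\ref{rem:one}]
Take $\beta$ as in Step~2 of setting (A). The quantity $nT_c(\mu_n,\nu)$ is the minimum of $\sum_i\rho_ic(X_i,\cdot)$ over probability measures with $\sum_i\rho_i=n\nu$. It is semiconcave in $(X_1,\dots,X_n)$, and its gradient in $X_i$ is almost everywhere $X_i-\mathrm{mean}(\rho_i)$ for a minimizer. As $\rho_i\le n\nu$, we have $\KL(\rho_i|\pi_{X_i})\le L-\rho_i\iota(X_i,\cdot)$. The Poincar\'e inequality for $\mu^{\otimes n}$ and \eqref{eq:T1} give
\[
n\Var\big(T_c(\mu_n,\nu)-\mu_nf_\beta\big)\le\frac1n\sum_i\E|\mathrm{mean}(\rho_i)-b(X_i)|^2\le\frac{2\Delta_\beta}\alpha ,
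\]
where we used that $\E T_c(\mu_n,\nu)\le\E T_c(\mu_{n-1},\nu_{n-1})$ by convexity. The claim follows from \eqref{eq:defA} and \eqref{eq:transfer}.
\end{proof}

\end{document}
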